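\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbb P}\def\eps{\varepsilon}
\def\CL{\mathrm{CL}}\def\THK{\mathrm{TH}}\def\DR{\mathrm{DR}}\def\MV{\mathrm{MV}}

\begin{document}
\title{\bf Truncation of long-range percolation with general jump kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider percolation on $\Z^d$, $d\ge2$, in which the edge from $x$ to $x+z$ is open with probability $1-e^{-J(z)}$. We show that if $\sum_zJ(z)=\infty$ and $J$ is not carried by a line, then an infinite cluster remains after all sufficiently long edges are deleted. This answers the truncation question in the plane. More precisely, percolation occurs as soon as the mass of $J$ outside every line through the origin exceeds an absolute constant. No symmetry or regularity of $J$ is assumed, and the edges may be directed. We also settle the truncation question for oriented percolation and for the contact process in every space dimension, including dimension one.
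\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Motivating example}

Suppose that a translation invariant long-range percolation model has infinite expected degree. Does it still percolate when all edges longer than some large $N$ are removed? This is the \emph{truncation question}. It goes back at least to \cite{SSV}, and it was answered for $d\ge3$ in \cite{FL,Ba}. In the plane, earlier answers needed extra assumptions on the edge probabilities. The following example shows what has to be overcome.

\begin{example}\label{ex}
On $\Z^2$, let $J(\pm2^ke_i)=1/k$ for $k\ge1$ and $i=1,2$, and let $J=0$ elsewhere. Open the edge $\{x,x+z\}$ with probability $1-e^{-J(z)}$. There are two natural scale functions. The first is read off from the kernel:
\[
\phi_j(r):=\Big(\sum_{r<|z|\le2r}J(z)\Big)^{-1}.
\]
The second, $\phi(r)$, is the largest $M$ such that, with probability at least $1/2$, the origin is joined inside the ball of radius $r$ to at least $M$ sites.

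\smallskip
{\bf Claim 1.} For $r\ge2$, $\phi_j(r)$ is comparable to $\log r$. For fixed $L>1$ and large $r$, the edges with length in $(r,Lr]$ do not percolate.

\smallskip
{\bf Claim 2.} For some $N$, the edges of length at most $N$ percolate, and $\phi(r)\ge r/N$ for all $r$.
\end{example}

The claims are checked in the appendix. At large scales the kernel is weak, but the cluster built from shorter edges is much larger than $\phi_j(r)$. Hence many edges of length about $r$ leave that cluster.

This point of view is loosely analogous to that of Chen, Kumagai and Wang \cite{CKW}. For a symmetric jump process, they keep the scale function $\phi_j$ of the kernel separate from the scale function $\phi$ of the exit times. They then run a truncated process, insert the long jumps by Meyer's construction, and choose the truncation level by comparing the two contributions. In their setting $\phi\le c\,\phi_j$ always holds.

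In percolation the size of a cluster replaces the exit time, and this inequality can fail. We exploit a dichotomy. If $\phi$ is much larger than $\phi_j$ at one scale, then jumps of that scale can be made almost at will. If not, the mass of $J$ is spread over many scales, and inserting long jumps enlarges the cluster by a large factor. For a kernel of finite range, the second alternative cannot be repeated forever.

\subsection{Setting}\label{S:set}

Let $J:\Z^d\setminus\{0\}\to[0,\infty)$, and write $J(A):=\sum_{z\in A}J(z)$. A \emph{step} is a point $z$ with $J(z)>0$. In the \emph{directed model}, the edges $(x,x+z)$ are independently open with probability $1-e^{-J(z)}$. We call $x$ the \emph{tail} of this edge. If $J(z)=J(-z)$, the \emph{undirected model} is defined in the same way with the edges $\{x,x+z\}$.

In either model, $\theta(J)$ is the probability that open paths from $0$ reach infinitely many sites. Set
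\[
J^{(N)}:=J\,{\bf1}_{\{|z|\le N\}},\qquad D(J):=\inf_\ell J(\Z^d\setminus\ell).
\]
Here and below, all lines $\ell$ pass through the origin. Since $1-e^{-p}\le p$, our sufficient conditions also apply to a model given by edge probabilities $p(z)$, on taking $J=p$.

The proofs reduce everything to the following situation.

\begin{itemize}
\item[{\bf(O)}] The model is directed, and its sites form a countable subgroup of $\R^2$. There are finitely many steps, and they all lie in $\{\tau>0\}$ for some linear functional $\tau$.
\end{itemize}

\emph{Coordinates} are pairs of independent linear functionals on $\R^2$. For a linear functional $\lambda$, put $\|\lambda\|_E:=\sup_E|\lambda|$. For a seminorm $\nu$, a \emph{$\nu$-shell} is a set $\{R<\nu\le2R\}$ with $R>0$.

\begin{definition}
Assume (O).

(i) Let $E$ be a bounded set containing $0$, and let $F\subset E$. The \emph{cloud condition} $\CL(E,F;M,\delta)$ holds if, with probability at least $1-\delta$, at least $M$ sites of $F$ are reached from $0$ by open paths inside $E$.

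(ii) The \emph{thickness condition} $\THK(Q,\delta)$ holds if there are a compact convex set $E=-E$ and numbers $M\ge1$, $m>0$ such that $Mm\ge Q$, $\CL(E,E;M,\delta)$ holds, and
\begin{equation}\label{e:th}
J\big(|\lambda|>10^6\|\lambda\|_E\big)\ge m\quad\text{for every linear functional }\lambda\ne0.
\end{equation}

(iii) The \emph{drift condition} $\DR(Q,\delta)$ holds if there are coordinates $(x,y)$, numbers $T>0$, $X,r\ge0$, $M\ge1$, sets $F\subset E$ and a set $S$ of steps such that $MJ(S)\ge Q$, $\CL(E,F;M,\delta)$ holds, and
\begin{equation}\label{e:dr}
\begin{gathered}
E\subset\{|x|\le11T-X,\ |y|\le r\},\qquad F\subset\{x\ge T+X\},\\
S\subset\{|x|\le X,\ |y|>1000r\}.
\end{gathered}
\end{equation}

(iv) The \emph{two moves condition} $\MV(\delta)$ holds if there are coordinates $(x_1,x_2)$ with the following property. Let $\Lambda:=\{|x_1|\vee|x_2|\le300\}$ and
\[
F_1:=\{x_1\ge1,\ |x_2|\le x_1/4\},\qquad F_2:=\{x_2\ge1,\ |x_1|\le x_2/4\}.
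\]
For each $i$, with probability at least $1-\delta$, an open path inside $\Lambda$ leads from $0$ to $F_i$.
\end{definition}

\subsection{Main results}

The first two theorems hold for the directed model and, when $J$ is symmetric, for the undirected model.

\begin{theorem}\label{T1}
Let $d\ge2$ and $J(\Z^d)=\infty$. The following are equivalent.

$(1)$ The steps of $J$ do not all lie on one line.

$(2)$ $\theta(J^{(N)})>0$ for some $N$.

$(3)$ $\lim_{N\to\infty}\theta(J^{(N)})=1$.
\end{theorem}

\begin{theorem}\label{T2}
For every $\eps\in(0,1)$ there is $D_\eps<\infty$, depending only on $\eps$, such that the following holds. If $d\ge2$ and $D(J)>D_\eps$, then $\theta(J^{(N)})\ge1-\eps$ for all large $N$.
\end{theorem}

Both theorems come from the chain of implications
\[
\THK\Longrightarrow\DR\Longrightarrow\MV\Longrightarrow\text{percolation}.
\]
They have the following consequences.

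\begin{theorem}\label{T3}
For every $\eps\in(0,1)$ there is $C_\eps<\infty$, depending only on $\eps$, such that each model below survives from the origin with probability at least $1-\eps$, even after truncation at a sufficiently large range.

$(1)$ Undirected percolation on $\Z^d$, $d\ge2$, whose edge probabilities are invariant under permutations and sign changes of the coordinates, and whose expected degree exceeds $C_\eps$.

$(2)$ Oriented percolation on $\Z^d\times\Z_+$, $d\ge1$, in which $(x,n)\to(x+z,n+1)$ is open with probability $p(z)$, and $\sum_zp(z)>C_\eps$.

$(3)$ The contact process on $\Z^d$, $d\ge1$, with recovery rate $1$, in which $x$ infects $x+z$ at rate $a(z)$, and $\sum_{z\ne0}a(z)>C_\eps$.
\end{theorem}

\subsection{Remarks and discussions}

\begin{remark}
We compare these results with earlier work.

(i) The classical form of the question concerns $\Z^2$ with edges parallel to the axes, an edge of length $n$ being open with probability $p_n$, where $\sum p_n=\infty$. Positive answers under extra hypotheses were given in \cite{SSV,MSV,FLS,FL,LS}. For example, \cite{FLS} assumes $\limsup p_n>0$.

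(ii) Friedli and de Lima \cite{FL} solved the axis-parallel problem for $d\ge3$. The closest work to ours is that of B\"aumler \cite{Ba}. For undirected percolation with $d\ge3$, he proved the truncation property for general irreducible kernels, and also that an expected degree of $10^{400}$ suffices in the isotropic case. Those cases of Theorems \ref{T1} and \ref{T3}(1) are his.

(iii) For oriented percolation and the contact process, van Enter, de Lima and Valesin \cite{ELV} treated axis-parallel kernels in space dimension at least two. Kernels that do not vanish at infinity were treated in \cite{AHLV}. See \cite{CdL} for results under square non-summability.

(iv) As far as we know, the planar case and the oriented and contact process cases in one space dimension were open. We also know of no earlier version of Theorem \ref{T2} for directed kernels without symmetry.
\end{remark}

\begin{remark}
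(i) In Theorem \ref{T2}, $D(J)$ cannot be replaced by $J(\Z^d)$, because a finite range model on a line never percolates. On the other hand, no model with $J(\Z^d)<1$ percolates. So Theorem \ref{T3}(1) locates the critical expected degree between two absolute constants. We make no attempt to optimize the constants.

(ii) From \cite{CKW} we borrow the language of two scale functions, but none of its theorems. Growing clusters scale by scale is familiar from Newman and Schulman \cite{NS}; here the scales are chosen from the quantiles of $J$. The block argument in Proposition \ref{P:mv} is standard \cite{Du}. The choice of coordinates in Proposition \ref{P:th} follows the proof of Auerbach's lemma.
\end{remark}

Section \ref{S2} shows how long jumps are inserted into a cloud. Section \ref{S3} proves that $\DR$ implies percolation. Section \ref{S4} proves $\THK\Longrightarrow\DR$, which is where general anisotropic kernels are handled, and deduces Theorems \ref{T1} and \ref{T2}. Section \ref{S5} contains the applications. Assumption (O) is in force from now until the end of Subsection \ref{S41}.

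\section{Implications of the cloud condition}\label{S2}

The event in $\CL(E,F;M,\delta)$ depends only on edges with both endpoints in $E$. To \emph{grow a cloud at $v$} means to examine the translate of this event by $v$.

\begin{lemma}\label{L:jump}
Assume $\CL(E,F;M,\delta)$, and let $S$ be a set of steps disjoint from $E-E$. With probability at least $1-\delta-e^{-MJ(S)}$, there is an open path from $0$ to $F+S$ which stays in $E$ until its last edge.
\end{lemma}

\begin{proof}
Reveal the edges inside $E$, and let $A$ be the set of sites of $F$ that are reached. The edges $(v,v+z)$ with $v\in A$ and $z\in S$ leave $E$, so they have not been revealed. They are all closed with conditional probability $e^{-|A|J(S)}$.
\end{proof}

The next lemma says that a kernel spread over many shells enlarges the cloud. The error $\delta$ is paid only once, which is what allows an unbounded number of iterations.

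\begin{lemma}\label{L:grow}
Assume $\CL(E,F;M,\delta)$ with $\delta\le1/5$. Let $\nu$ be a seminorm, $r\ge0$, and $S$ a set of steps, with $\nu\le r$ on $E$ and $\nu>4r$ on $S$. Let $G\ge4$ be an integer and $\eta\ge1/M$. Suppose that
\[
J(S)\ge3G\eta,\qquad J(S\cap\Sigma)\le\eta\quad\text{for every $\nu$-shell }\Sigma.
\]
Then $\CL\big(E\cup(F+S+E),\,F+S+F;\,GM/4,\,\delta+e^{-G/8}\big)$ holds.
\end{lemma}

\begin{proof}
Scan the shells $\{2^j<\nu\le2^{j+1}\}$ in increasing order. Collect the steps of $S$ in consecutive shells until their mass reaches $\eta$, discard the next shell, and repeat. Each round uses mass less than $3\eta$. We therefore obtain sets $S_1,\dots,S_G\subset S$ with $J(S_i)\ge\eta$. Because of the discarded shells, the values of $\nu$ on different $S_i$ differ by more than $4r$.

Grow a cloud at $0$, and suppose that it reaches a set $A\subset F$ with $|A|\ge M$. For each $i$, reveal the edges from $A$ with step in $S_i$. One of them is open with probability at least $1-e^{-1}$. In that case choose one, call its head $v_i$, and grow a cloud at $v_i$.

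On $v_i+E$, the seminorm $\nu$ is within $2r$ of one of its values on $S_i$. Hence the sets $v_i+E$ are disjoint from each other and from $E$. So, given the first cloud, the $G$ trials are independent, and each produces $M$ sites of $F+S+F$ with probability at least $(1-e^{-1})(1-\delta)\ge1/2$. By Hoeffding's inequality, at least $G/4$ trials succeed with probability at least $1-e^{-G/8}$.
\end{proof}

\section{Implications of $\MV$ and $\DR$}\label{S3}

\subsection{$\MV\Longrightarrow$ percolation}

\begin{proposition}\label{P:mv}
For every $\eps>0$ there is $\delta_\eps\in(0,1)$, depending only on $\eps$, such that $\MV(\delta_\eps)$ implies $\theta(J)\ge1-\eps$.
\end{proposition}

\begin{proof}
Assume $\MV(\delta)$ with $\delta$ small. Write $\tau=ax_1+bx_2$. By exchanging the coordinates and rescaling $\tau$, we may assume that $|b|\le|a|=1$. On $F_1$ the functional $\tau$ has the sign of $a$, and $\tau$ increases along open paths. So $a=1$. Put $s:=x_2-x_1/2$ and $L:=600$. Then
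\[
\tau\ge\tfrac34\ \text{ and }\ s\le-\tfrac14\ \text{ on }F_1,\qquad s\ge\tfrac14\ \text{ on }F_2,\qquad|\tau|,|s|\le L\ \text{ on }\Lambda.
\]

(i) \emph{Moves.} Let $\mathcal F_t$ be generated by the edges with tail in $\{\tau<t\}$. Only finitely many sites are reached from a site $v$ inside $v+\Lambda$. The \emph{$i$-move from $v$} goes to the one in $v+F_i$ with the least value of $\tau$, ties being broken by a fixed order. It fails if there is no such site.

The event that the move ends at $v'$ belongs to $\mathcal F_{\tau(v')}$, and moves from $v'$ are independent of $\mathcal F_{\tau(v')}$. Thus, in a sequence of successive moves, each one fails with conditional probability at most $\delta$.

(ii) \emph{Steering.} Let $W:=10L$ and $H:=50L^2$. For integers $n\ge0$ and $j$ with $j+n$ even, set
\[
B_{j,n}:=\{nH\le\tau\le nH+L,\ |s-jW|\le2L\}.
\]
Start at a site $v\in B_{j,n}$ and fix $\sigma=(j\pm1)W$. Make a $1$-move when $s>\sigma$ and a $2$-move otherwise, until $\tau\ge(n+1)H$.

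While $|s-\sigma|>L$, each move reduces $|s-\sigma|$ by at least $1/4$. Once $|s-\sigma|\le L$, this remains true. That happens after at most $48L$ moves, and hence before $\tau$ reaches $(n+1)H$. From then on there are at most $4L+1$ consecutive $2$-moves, and every $1$-move increases $\tau$ by at least $3/4$. So the number of moves is bounded by an absolute constant $n_0$.

If no move fails, stop the resulting path at its first site with $\tau\ge(n+1)H$. This site lies in $B_{j\pm1,n+1}$. Therefore, with probability at least $1-2n_0\delta$, the site $v$ is joined to both $B_{j-1,n+1}$ and $B_{j+1,n+1}$ by open edges with tails in
\begin{equation}\label{e:reg}
\{nH\le\tau<(n+1)H,\ |s-jW|\le2W\}.
\end{equation}

(iii) \emph{Blocks.} Call $(j,n)$ \emph{occupied} if some site of $B_{j,n}$ is reached from $0$ by open edges with tails in $\{\tau<nH\}$. In that case let $v_{j,n}$ be the first such site in a fixed order; it is $\mathcal F_{nH}$-measurable. Call $(j,n)$ \emph{bad} if it is occupied and the event in (ii) fails for $v=v_{j,n}$.

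The block $(0,0)$ is occupied. If $(j,n)$ is occupied and not bad, then both $(j\pm1,n+1)$ are occupied.

Badness at level $n$ is $\mathcal F_{(n+1)H}$-measurable. Given $\mathcal F_{nH}$, blocks of level $n$ whose indices differ by at least $6$ are bad independently, since their regions \eqref{e:reg} are disjoint. Conditioning level by level, we get
\[
\P(\text{all blocks in }\mathcal B\text{ are bad})\le\rho^{|\mathcal B|},\qquad\rho:=(2n_0\delta)^{1/3},
\]
for every finite set $\mathcal B$ of blocks.

Now use the contour argument for oriented percolation \cite[Section 10]{Du}. Consider the blocks reached from $(0,0)$ by oriented paths whose blocks, except possibly the last, are not bad. They are all occupied. If there are finitely many, they are enclosed by a contour of some length $k\ge4$. There are at most $3^k$ contours of length $k$, and each forces at least $k/4$ specified blocks to be bad. Hence $1-\theta(J)\le\sum_{k\ge4}3^k\rho^{k/4}$, which tends to $0$ with $\delta$.
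\end{proof}

\subsection{$\DR\Longrightarrow\MV$}

In this subsection and the next, given $M$ and a mass $m$, we write
\begin{equation}\label{e:par}
Q=Mm,\qquad G=\lfloor\sqrt Q\rfloor,\qquad\eta=\frac m{24G}.
\end{equation}
Then $M\eta\ge\sqrt Q/24$. We fix an absolute constant $Q_0$ such that for $Q\ge Q_0$,
\[
G\ge64,\qquad e^{-G/8}\le1/Q,\qquad e^{-\sqrt Q/48}\le1/Q.
\]

\begin{proposition}\label{P:dr}
If $Q\ge Q_0$ and $\delta+2/Q\le1/5$, then $\DR(Q,\delta)$ implies $\MV(\delta+2/Q)$.
\end{proposition}

\begin{proof}
We use induction on the number of steps in $S$. Put $m:=J(S)$. Increasing $Q$ if necessary, we may use the notation \eqref{e:par}.

{\bf Case 1:} $J(S\cap\{R<|y|\le2R\})>\eta$ for some $R>0$. Then $r<R/500$. After changing the sign of $y$ if necessary, $S_+:=S\cap\{R<y\le2R\}$ has mass at least $\eta/2$. Take $x_1:=x/T$ and $x_2:=100y/R$.

On $F$ we have $1\le x_1\le11$ and $|x_2|\le1/5$, so $F\subset F_1$. On $F+S_+$ we have $|x_1|\le11$ and $99\le x_2\le201$, so $F+S_+\subset F_2$. Both $E$ and $F+S_+$ lie in $\Lambda$. The cloud condition and Lemma \ref{L:jump} give $\MV(\delta+e^{-M\eta/2})$, and $e^{-M\eta/2}\le1/Q$.

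{\bf Case 2:} $S$ has mass at most $\eta$ in every $|y|$-shell. Let $\rho$ be a median of $|y|$ on $S$, so that both $S\cap\{|y|\le\rho\}$ and $S\cap\{|y|\ge\rho\}$ have mass at least $m/2$. Note that $\rho>1000r$.

Apply Lemma \ref{L:grow} to $S\cap\{|y|\le\rho\}$ with $\nu=|y|$. It gives $\CL(E',F';GM/4,\delta+1/Q)$, where, by \eqref{e:dr},
\[
E'\subset\{|x|\le22T-X,\ |y|\le2\rho\},\qquad F'\subset\{x\ge2T+X\}.
\]
Let $S':=S\cap\{|y|>2000\rho\}$. Twelve shells cover $\{\rho\le|y|\le2000\rho\}$, so $J(S')\ge m/2-12\eta\ge m/4$. Thus $(GM/4)J(S')\ge2Q$.

We have verified $\DR(2Q,\delta+1/Q)$ with the data $2T$, $X$, $2\rho$ and the strictly smaller set $S'$. The induction hypothesis gives $\MV(\delta+1/Q+2/(2Q))$, as required. If $S$ has just one step, only Case 1 can occur.
\end{proof}

\section{Implications of $\THK$}\label{S4}

\subsection{$\THK\Longrightarrow\DR$}\label{S41}

The difficulty is that a growing cloud may become so wide that almost all remaining steps lie in one strip of comparable width. To prevent this, we choose new coordinates at every stage.

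\begin{proposition}\label{P:th}
Let $Q\ge Q_0$ and $\delta+2/Q\le1/5$, and put $Q':=10^{-7}\sqrt Q$. Then $\THK(Q,\delta)$ implies $\DR(Q',\,5\delta+10/Q+4e^{-Q'})$.
\end{proposition}

\begin{proof}
Let $E$, $M$ and $m$ be as in $\THK(Q,\delta)$, and write $K:=10^6$. Increasing $Q$ if necessary, we use the notation \eqref{e:par}. We first show that one of the following holds:
\begin{itemize}
\item[(a)] $\THK(2Q,\delta+1/Q)$, with a set $E'\supset2E$ that has non-empty interior;
\item[(b)] $\DR(Q',5\delta+4e^{-Q'})$.
\end{itemize}

(i) \emph{Choice of coordinates.} For a linear functional $\lambda$, let
\[
q(\lambda):=\max\{h:J(|\lambda|\ge h)\ge m/8\}=\max_{J(A)\ge m/8}\ \min_{z\in A}|\lambda(z)|,
\]
where $A$ runs over sets of steps. The function $q$ is continuous and homogeneous, and by \eqref{e:th} it is positive for $\lambda\ne0$. So $\{q=1\}$ is compact. Choose $\lambda_1,\lambda_2$ in this set maximizing $|\det(\lambda_1,\lambda_2)|$. By maximality, every $\lambda=a\lambda_1+b\lambda_2$ satisfies $|a|,|b|\le q(\lambda)$. Hence the norm $\nu:=|\lambda_1|\vee|\lambda_2|$ satisfies
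\begin{equation}\label{e:au}
|\lambda|\le2q(\lambda)\,\nu\quad\text{for all }\lambda,\qquad J(\nu>1)<m/4.
\end{equation}

Let $\rho$ be the largest number with $J(\nu\ge\rho)\ge m/2$. Then $0<\rho\le1$ and $J(\nu>\rho)<m/2$. By \eqref{e:th},
\begin{equation}\label{e:in}
J\big(\nu\le\rho,\ |\lambda|>K\|\lambda\|_E\big)>m/2\quad\text{for all }\lambda\ne0.
\end{equation}
Taking $\lambda=\lambda_1,\lambda_2$ shows that $\nu\le\rho/K$ on $E$. Let $S$ be the set of steps in $\{\rho\le\nu\le1\}$. Then $J(S)>m/4$.

(ii) \emph{Suppose that $S$ has mass at most $\eta$ in every $\nu$-shell.} Put $R_0:=1/(8K)$ and $S_0:=S\cap\{\nu\le R_0\}$. Since $23$ shells cover $\{R_0<\nu\le1\}$,
\[
J(S_0)\ge m/4-23\eta\ge m/8=3G\eta.
\]
In particular $\rho\le R_0$. Lemma \ref{L:grow}, with $r=\rho/K$, gives $\CL(E',E';GM/4,\delta+1/Q)$ for $E':=\{\nu\le2R_0\}$. Clearly $E'\supset2E$.

By \eqref{e:au}, $K\|\lambda\|_{E'}\le q(\lambda)/2$. So \eqref{e:th} holds for $E'$ with $m/8$ in place of $m$. As $(GM/4)(m/8)\ge2Q$, we have (a).

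(iii) \emph{Suppose that $J(S\cap\{R<\nu\le2R\})>\eta$ for some $R$.} Then $\rho\le2R$. For one of the four functionals $x=\pm\lambda_1,\pm\lambda_2$, the set $U_0:=S\cap\{R<x\le2R\}$ has mass greater than $\eta/4$. Moreover $\|x\|_E\le2R/K$. Let $y_0$ be the other coordinate, and put
\[
y_\alpha:=y_0-\alpha x\quad(\alpha\in\R),\qquad\eta':=\eta/(4\cdot10^5).
\]
Note that $M\eta'\ge Q'$.

Call a pair $(\alpha,h)$ \emph{admissible} if
\[
\|y_\alpha\|_E\le h\quad\text{and}\quad J(U_0\cap\{|y_\alpha|\le h\})\ge\eta'.
\]
Admissible pairs exist. They form a closed set, on which $\alpha$ is bounded when $h$ is bounded. Choose one with minimal $h\ge0$, and write $y:=y_\alpha$ and $U:=U_0\cap\{|y|\le h\}$. We claim that the set $V$ of steps in $\{|x|\le2R,\ |y|>10^4h\}$ satisfies
\begin{equation}\label{e:V}
J(V)\ge\eta'.
\end{equation}

If $h\le4\|y\|_E$, this follows from \eqref{e:in} with $\lambda=y$, because $\rho\le2R$ and $K/4\ge10^4$.

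Suppose instead that $h>4\|y\|_E$. On $U_0\setminus V$ we have $|y/x|\le10^4h/R$. Divide this range of slopes into $8\cdot10^4$ intervals of length $h/(4R)$, and let $\beta$ be the midpoint of one of them. Steps of $U_0$ with $y/x$ in that interval satisfy $|y_{\alpha+\beta}|\le h/4$. Also
\[
\|y_{\alpha+\beta}\|_E\le\frac h4+\frac{10^4h}R\cdot\frac{2R}K\le\frac h2.
\]
Since $(\alpha+\beta,h/2)$ is not admissible, these steps have mass less than $\eta'$. Thus $J(U_0\setminus V)\le8\cdot10^4\eta'$. As $J(U_0)>10^5\eta'$, this proves \eqref{e:V}.

Now grow a cloud at $0$, and follow an open edge that leaves it with step in $U$. Do this four times in succession, and then grow a fifth cloud. The five translates of $E$ are disjoint, since $x>R$ on $U$ while $\|x\|_E\le2R/K$. So each operation uses edges that have not been revealed before. As in Lemma \ref{L:jump}, all operations succeed with probability at least $1-5\delta-4e^{-M\eta'}$.

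The paths obtained stay in $\{|x|\le9R,\ |y|\le9h\}$, and the $M$ sites of the last cloud lie in $\{x\ge3R\}$. Hence \eqref{e:dr} holds with $T=R$, $X=2R$, $r=9h$ and the set of steps $V$. By \eqref{e:V}, we have (b).

(iv) \emph{Iteration.} Repeat the argument as long as (a) holds. The quantity $\delta+2/Q$ does not increase, and $Q$ does not decrease. By \eqref{e:th}, the sets $E$ stay in a fixed bounded set, since there are finitely many steps. They have non-empty interior after the first stage, and they at least double at each stage. So (b) occurs after finitely many stages. At that stage the error is at most the original $\delta+2/Q$, and the proposition follows.
\end{proof}

Propositions \ref{P:mv}, \ref{P:dr} and \ref{P:th} combine to give the following statement.

\begin{proposition}\label{P:all}
For every $\eps>0$ there are $Q_\eps<\infty$ and $\gamma_\eps>0$, depending only on $\eps$, such that under {\rm(O)}, $\THK(Q_\eps,\gamma_\eps)$ implies $\theta(J)\ge1-\eps$.
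\end{proposition}

\subsection{From $\Z^d$ to (O)}

We will discard all steps except finitely many in an open half-space. The remaining steps contain no pair $\pm z$. So the resulting directed model is contained in the directed model and, for symmetric $J$, in the undirected model.

\medskip\noindent{\bf Proof of Theorem \ref{T2}.}
Let $D=D_\eps:=4Q_\eps$. We first check that $D(J^{(N)})>D$ for some $N$. If not, there are lines $\ell_N$ with $J^{(N)}(\Z^d\setminus\ell_N)\le D$. Choose $N_0$ with $J^{(N_0)}(\Z^d)>D$. For $N\ge N_0$, the line $\ell_N$ contains a step of $J^{(N_0)}$. Hence some line $\ell$ occurs infinitely often, and $J(\Z^d\setminus\ell)\le D$. This contradicts $D(J)>D$. So we may assume that $J$ has finite support.

Almost every linear map $\R^d\to\R^2$ is injective on $\Z^d$ and preserves linear independence of pairs in $\Z^d$. Using such a map, regard $\Z^d$ as a subgroup of $\R^2$. Every line still misses mass at least $D$.

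Call a ray from the origin \emph{heavy} if its mass is at least $D/4$. If two heavy rays are not collinear, keep only the steps on these two rays. They lie in an open half-plane.

Otherwise, discard a line containing all heavy rays. The remaining mass is at least $D$, so some open half-plane carries at least $D/2$ of it. Keep only those steps. Any line meets this half-plane in at most one ray, of mass less than $D/4$.

In both cases (O) holds and every line misses mass at least $D/4=Q_\eps$. This is $\THK(Q_\eps,0)$ with $E=\{0\}$ and $M=1$. Proposition \ref{P:all} completes the proof. \qed

\medskip\noindent{\bf Proof of Theorem \ref{T1}.}
The implication $(3)\Longrightarrow(2)$ is trivial. For $(2)\Longrightarrow(1)$, suppose that all steps lie on a line. In a finite range model on that line, there are almost surely points on both sides of the origin that no open edge passes over. So $\theta(J^{(N)})=0$.

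It remains to prove $(1)\Longrightarrow(3)$. If $D(J)=\infty$, apply Theorem \ref{T2}. Otherwise some ray $\R_+u$ has infinite mass, and by (1) there is a step $v\notin\R u$. Keep only $v$ and the steps on this ray, and work in the plane spanned by $u$ and $v$.

Fix $\eps$, and choose $M\ge1$ with $MJ(v)\ge Q_\eps$. Almost surely, infinitely many open edges lead from $0$ into the ray. So $\CL(E,E;M,\gamma_\eps)$ holds for $E=\{tu:|t|\le L\}$ when $L$ is large. Choose $N\ge|v|$ so large that the steps $tu$ with $t>10^6L$ and $|tu|\le N$ have mass at least $J(v)$, and truncate at $N$.

Then (O) holds, and so does \eqref{e:th} with $m=J(v)$. Indeed, we use the step $v$ when $\lambda(u)=0$, and the long steps on the ray when $\lambda(u)\ne0$. Proposition \ref{P:all} gives $\theta(J^{(N)})\ge1-\eps$. \qed

\section{Applications}\label{S5}

\subsection{Isotropic models, oriented percolation and the contact process}

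\noindent{\bf Proof of Theorem \ref{T3}.}
(1) Take $J=p$. Every line is mapped to a different line by some symmetry of the kernel. So no line carries more than half of the mass, and $D(J)\ge\frac12\sum_zp(z)$. Apply Theorem \ref{T2}.

(2) Take $J(z,1)=p(z)$ on $\Z^{d+1}$. A line contains at most one step, so $D(J)\ge\sum_zp(z)-1$. Apply Theorem \ref{T2}.

(3) Put $D:=D_\eps+1$, and let $t>0$ be small, depending only on $D$. If $\sum a(z)>2D/t$, we may lower the rates so that $a$ has finite support and $t\sum a(z)=2D$.

Use the graphical construction. Draw an arrow $(x,n)\to(x+z,n+1)$ for each infection mark from $x$ to $x+z$ during $(nt,(n+1)t]$. Add an independent Poisson$(2D)$ number of arrows $(x,n)\to(x,n+1)$. Call $(x,n)$ \emph{safe} if $x$ has no recovery mark during $((n-1)t,(n+1)t]$, and erase all arrows out of unsafe sites. An infinite path of arrows from $(0,0)$ implies that the contact process survives.

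The safety variables are independent of the arrows and independent over $x$. They are $1$-dependent in $n$, with density $e^{-2t}$. By \cite{LSS}, a $1$-dependent sequence whose density is close enough to $1$ dominates an i.i.d.\ sequence of any prescribed density $1-t'<1$. So we may replace the safety variables by i.i.d.\ Bernoulli$(1-t')$ variables $\xi$, with $t'$ as small as we like.

The number of arrows out of a site is then $\xi\cdot\mathrm{Poi}(4D)$, and their targets are i.i.d. For small $t'$ this number stochastically dominates $\mathrm{Poi}(2D)$, because
\[
\sup_{k\ge1}\frac{\P(\mathrm{Poi}(2D)\ge k)}{\P(\mathrm{Poi}(4D)\ge k)}<1.
\]
Hence the arrows dominate the directed model on $\Z^{d+1}$ with $J(0,1)=D$ and $J(z,1)=ta(z)/2$ for $z\ne0$. This kernel has $D(J)\ge D$, so Theorem \ref{T2} applies. \qed

\subsection{Potts models}

Consider the ferromagnetic $q$-state Potts model on $\Z^d$, $d\ge2$, at inverse temperature $\beta>0$. Suppose that its symmetric couplings $J$ are non-summable and not carried by a line. For the truncated couplings, the random-cluster measure has edge parameters $p(z)=1-e^{-\beta J^{(N)}(z)}$. It dominates independent percolation with parameters
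\[
\frac{p(z)}{p(z)+q(1-p(z))}\ge\frac{p(z)}q;
\]
see \cite[Chapter 3]{Gr}. The sum of these parameters diverges as $N\to\infty$. By Theorem \ref{T1}, the model with couplings $J^{(N)}$ has positive spontaneous magnetization for all large $N$. This extends to the plane the corresponding results of \cite{FL,Ba}.

\section{Appendix: The claims in Example \ref{ex}}

For $r\ge2$ there is exactly one $k$ with $r<2^k\le2r$, and then $\phi_j(r)=k/4$. The steps with length in $(r,Lr]$ have total mass at most $4(1+\log_2L)/\log_2r$, which is less than $1$ for large $r$. The expected number of open self-avoiding paths of $n$ such steps from the origin then tends to $0$. This proves Claim 1.

By Theorem \ref{T1}, $\theta(J^{(N)})>1/2$ for some $N$. An infinite self-avoiding path from $0$ with steps of length at most $N$ visits at least $r/N$ sites before it leaves the ball of radius $r$. This proves Claim 2.

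\end{document}
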